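\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\def\qed{\hfill \rule{4pt}{7pt}}
\def\pf{\noindent {\it Proof. }}
\newcommand{\claim}[2]{\begin{itemize}\item[(#1)] #2\end{itemize}}

\begin{document}

\title{Subdivisions of $K_5$ in 4-connected graphs of minimum degree five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a 4-connected nonplanar graph and let $v\in V(G)$. We show that if all vertices other than $v$ have degree at least 5, then $G$ contains a subdivision of $K_5$ in which $v$ is not a branch vertex. Hence the first of the four outcomes in a theorem of He, Wang and Yu on 2-vertices in $K_4^-$ always holds, and the $K_4^-$ is not needed. The result strengthens the Kelmans-Seymour theorem, which the proof does not use. We also prove Mader's conjecture that every graph of minimum degree at least 5 contains $K_4^-$ or a subdivision of $K_5$.
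\end{abstract}

\section{Introduction}

Graphs are finite and simple. We write $TK$ for a subdivision of a graph $K$, and $K_4^-$ for $K_4$ with one edge deleted. Kelmans and Seymour conjectured that a 5-connected graph with no $TK_5$ is planar. Ma and Yu \cite{MY10,MY13} proved this for graphs containing $K_4^-$, and He, Wang and Yu \cite{I,II,III,IV} proved it in general.

Their proof contracts a connected subgraph to one vertex, and so needs to control how a $TK_5$ uses that vertex. The main theorem of \cite{II} concerns a 5-connected nonplanar graph $G$ and a vertex $y_2$ that has degree 2 in an induced $K_4^-$. It gives one of four outcomes:
\begin{itemize}
\item[(a)] a $TK_5$ that does not have $y_2$ as a branch vertex;
\item[(b)] a $K_4^-$ avoiding $y_2$;
\item[(c)] a 5-separation with a specific 9-vertex side;
\item[(d)] a $TK_5$ whose edges at $y_2$ lie among the two in the $K_4^-$ and any three prescribed others.
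\end{itemize}
The main theorem of \cite{III} is an analogue for vertices of degree 3 in $K_4^-$. We show that (a) always holds, for every vertex, and under weaker hypotheses.

\begin{theo}\label{main}
Let $G$ be a $4$-connected nonplanar graph and $v\in V(G)$. If every vertex other than $v$ has degree at least $5$, then $G$ contains a $TK_5$ in which $v$ is not a branch vertex.
\end{theo}

None of the parameters can be improved. In $K_6$ one cannot forbid two vertices, and $K_{4,4}$ shows that degree 4 is not enough. To see that 3-connectivity is not enough, replace each vertex of $K_{3,3}$ by an icosahedron, attaching its three edges to the three vertices of a face. A $TK_5$ would have all its branch vertices in one icosahedron and would leave it at most once, so it could be drawn in the plane.

With no connectivity assumption, a planar side of a small separation is the only obstruction.

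\begin{theo}\label{side}
Let $G$ be a graph of minimum degree at least $5$ that contains no $TK_5$. Then there is a nonempty $X\subseteq V(G)$ such that $|N(X)|\le 3$ and $G[X\cup N(X)]$ has a plane drawing with $N(X)$ on the outer face. In particular, $G$ contains $K_4^-$.
\end{theo}

The last assertion was conjectured by Mader \cite{Ma98}. The closest results we know are for minors. Lo showed that 4-connected nonplanar graphs of minimum degree at least 5 have a $K_6^-$ minor (see \cite{KS26}), and a planar side as in Theorem~\ref{side} is found for $K_5$-minor-free graphs in \cite{ZLH26}. Our method needs degree 5, and it does not settle Haj\'os' conjecture for $K_5$ (see \cite{Dom26} for recent progress).

Several ideas below come from earlier work. A maximal contracted set is used in \cite{Ma98,IV}, and a forbidden branch vertex in \cite{Th97}. Building a $TK_5$ from a wheel in a planar side and two crossing paths is the method of \cite{MY10}; see also \cite{I,XXYY}. Lemma~\ref{hub} is a count in the manner of Lebesgue, and Lemma~\ref{spider} is in the spirit of the ordering arguments of Mader \cite{Ma73} and Diwan \cite{Di20}. The main difference from \cite{IV} is that our contractions preserve only a $K_5$ minor, and not connectivity. In exchange, we contract vertices in an order that lets the contracted set supply a branch vertex.

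Section 2 lists the classical results we need. In Section 3 we find a $TK_5$ when a suitable part of the graph is planar. In Section 4 we determine what is left when no further contraction preserves a $K_5$ minor. Theorems~\ref{main} and \ref{side} are proved in Section 5.

\section{Previous results}

For $X\subseteq V(G)$, let $N_G(X)$, or $N(X)$, be the set of vertices outside $X$ with a neighbor in $X$. We often identify a vertex set with the subgraph it induces, and write $X+x$ for $X\cup\{x\}$. If $D$ is connected, then $G/D$ is the simple graph obtained by contracting $D$. The length of a face $f$ of a plane graph is $|f|$.

The first result is the two paths theorem, in the form given in \cite[Section 2]{RS90}.

\begin{lem}\label{cross}
Let $\Omega=\{v_1,\ldots,v_n\}$ be a set of $n\ge4$ vertices of a graph $G$ such that every nonempty subset of $V(G)-\Omega$ has at least four neighbors. Then one of the following holds:
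\begin{itemize}
\item[$(i)$] For some $i<j<k<l$ there are disjoint paths from $v_i$ to $v_k$ and from $v_j$ to $v_l$ with no internal vertex in $\Omega$.
\item[$(ii)$] $G$ can be drawn in a closed disc with $v_1,\ldots,v_n$ on the boundary in this order.
\end{itemize}
\end{lem}

The next combines theorems of Perfect \cite{Pe68} and Menger.

\begin{lem}\label{fan}
Let $G$ be a graph, $x\in V(G)$ and $U\subseteq V(G-x)$. Call $I\subseteq V(G-x)$ independent if there are paths from $x$ to all vertices of $I$ that pairwise meet only in $x$ and have no internal vertex in $U$. This defines a matroid. If $U=\emptyset$, the rank of a set $B$ is the least size of a subset of $V(G-x)$ meeting all paths from $x$ to $B$.
\end{lem}

We use Wagner's theorem \cite{Wa37} in the following form.

\begin{lem}\label{wagner}
A $3$-connected graph with no $K_5$ minor is planar, or is the cubic Wagner graph, or has a $3$-cut leaving at least three components. In particular, a $4$-connected graph with no $K_5$ minor is planar.
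\end{lem}

Indeed, by \cite{Wa37}, an edge-maximal $K_5$-minor-free graph that is 3-connected is the Wagner graph or is obtained by pasting plane triangulations along triangles. We may take these triangulations to have no separating triangles. If no triangle lies in three of them, the result is planar.

We also use three standard facts (see \cite{Di}). A subdivision of a 3-connected planar graph has an essentially unique drawing. The facial cycles of a 3-connected plane graph are induced and nonseparating. Finally, by the block decomposition, if $a,b,c$ are vertices of a connected graph $H$, then either $H$ has a $K_3$ minor with $a,b,c$ in distinct branch sets (a {\it rooted triangle}), or for some vertex $w$ no component of $H-w$ contains two of $a,b,c$.

\section{Planar parts}

Let $Y$ be a plane graph and $X\subseteq V(Y)$. Suppose that a vertex $x$ has degree 5, four faces at $x$ are triangles, and the fifth is bounded by a cycle of length at most 5. Let $A(x)$ consist of the vertices of that cycle other than $x$ and its two neighbors on the cycle; so $|A(x)|\le2$. We call $x$ a {\it hub} of $X$ if every face incident with a vertex of $A(x)+x$ is bounded and has all its vertices in $X$.

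\begin{lem}\label{hub}
Let $\Pi$ be a plane graph and $N$ a set of vertices on its outer face, such that $H:=\Pi-N$ is connected and has at least two vertices. Suppose all vertices of $H$ have degree at least $5$ in $\Pi$, except for at most $c$ vertices, which have degree $4$ and a neighbor in $N$. Let $\varepsilon=0$, or let $\varepsilon=|f|-3$ for a bounded face $f$ incident with a vertex of $N$. If
$$\max\{|N|,3\}+c\le 5+\varepsilon,$$
then $V(H)$ has two hubs, or a hub $x$ with $A(x)=\emptyset$.
\end{lem}

\pf By adding isolated vertices, assume $k:=|N|\ge3$. Let $n=|V(H)|$, let $\ell$ be the length of the outer walk of $H$, and let $r$ be the number of edges between $H$ and $N$. Let $\sigma$ be the sum of $|f|-3$ over the bounded faces of $H$. By Euler's formula, $|E(H)|=3n-3-\ell-\sigma$.

Add a vertex in the outer face of $\Pi$ adjacent to all of $N$, and join any two consecutive neighbors of it that are not yet adjacent. Euler's formula now gives
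$$|E(H)|+r+2k\le 3(n+k+1)-6-\sigma-\varepsilon .$$
Hence $r+c\le \ell+k-\varepsilon+c\le\ell+5$. Call a vertex of $H$ {\it outer} if it is on the outer walk, and {\it inner} otherwise. The sum of $6-d_H(y)$ over all $y\in V(H)$ is $6+2\ell+2\sigma$. Over the outer vertices it is at most $\ell+r+c\le 2\ell+5$. Therefore
$$\sum_{y\ {\rm inner}}(6-d_H(y))-2\sigma\ge1.$$

Inner vertices have degree at least 5 in $H$, so bounded faces of length at most 5 are bounded by cycles. Give each inner vertex $y$ charge $6-d_H(y)$. Each bounded face $f$ sends $-2(|f|-3)/|f|$ to each incident vertex, once per incidence. When $|f|\in\{4,5\}$, the share of an outer vertex is instead divided equally among the one or two vertices opposite it on $f$. The inner vertices now have total charge at least 1.

The shares for $|f|=4$, $|f|=5$ and $|f|\ge6$ are $-1/2$, $-4/5$ and at most $-1$. So an inner vertex $x$ with positive charge has degree 5 and at most one nontriangular face. That face has length at most 5, and the vertices opposite $x$ on it are inner. Thus $x$ is a hub, and its charge is at most $1/2$ unless $A(x)=\emptyset$. \qed

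\medskip

We will apply Lemma~\ref{hub} to induced subgraphs $H$ of a plane graph $Y$ with all of $Y-H$ in the outer face of $H$. The hubs obtained are then hubs in $Y$.

Let $X,K$ be disjoint vertex sets of a graph $G$, with $X\neq\emptyset$. Let $M=G-(X\cup K)$, and let $Y$ be $G[X\cup K]$ with the edges inside $K$ deleted. An {\it attachment} is a vertex of $Y$ with a neighbor in $M$. We call $(X,K)$ a {\it part} if $M$ is nonempty and connected, all vertices of $K$ are attachments, and $Y$ is drawn in a closed disc with the attachments on the boundary. A part is a {\it patch} if
\begin{itemize}
\item each vertex of $X$ has degree at least 5 in $G$ and at most one neighbor in $M$, and
\item $|K|\le3$, and the vertices of $K$ are consecutive in the cyclic order of the attachments.
\end{itemize}
The goal of this section is to show that a patch yields a $TK_5$.

\begin{lem}\label{inner}
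Let $(X,K)$ be a part of a $4$-connected graph $G$. Let $S\subseteq X$ be nonempty and connected, with $|N(S)|\le4$. If $S$ contains no attachment and its vertices have degree at least $5$, then $(S,K')$ is a patch for some $K'$.
\end{lem}

\pf The set $N(S)$ separates $S$ from $M$. So it has four vertices, each with a neighbor in every component of $G-N(S)$. Hence each of them is joined to an attachment by a path in $Y$ avoiding $S$ and the other three. Thus $S$ and its incident edges can be drawn in a disc with $N(S)$ on the boundary. Let $K'$ consist of any three vertices of $N(S)$. \qed

\medskip

Now let $(X,K)$ be a part such that $Y$ is 2-connected, with outer cycle $C$. Give each attachment the color red, the color blue, or both. Four distinct vertices $t_1,t_2,t_3,t_4$ in this order on $C$ {\it alternate} if $t_1,t_3$ are red and $t_2,t_4$ are blue. The coloring is {\it valid} if
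\begin{itemize}
\item each vertex of $X$ with at least two neighbors in $M$ has both colors,
\item some four vertices alternate, and
\item whenever $t_1,t_2,t_3,t_4$ alternate, $G$ has disjoint paths from $t_1$ to $t_3$ and from $t_2$ to $t_4$ with no edge or internal vertex in $Y$.
\end{itemize}

A {\it split} of a hub $x$ of $X$ is a pair $(R,S)$ of disjoint sets such that, for some $z,z'\in V(C)$,
\begin{itemize}
\item $R$ is a component of $Y-(A(x)\cup\{z,z'\})$, and $S$ is the component of $Y-N_Y(R)$ containing $x$,
\item $C-\{z,z'\}$ consists of two paths, one in $R$ and one in $S$, and
\item one color does not occur in $S$, and the path $C-S$ contains two vertices of that color with a vertex of the other color between them.
\end{itemize}
The split is {\it proper} if $N_Y(R)\cap A(x)\ne\emptyset$. List the attachments in $S$ in their order along $C$. The {\it width} of the split is $|S\cap K|$ plus the number of maximal runs of vertices of $X$ in this list.

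\begin{lem}\label{split}
Let $(X,K)$ be a part of a $4$-connected nonplanar graph $G$. Suppose that $Y$ is $2$-connected, all vertices of $X$ have degree at least $5$ in $G$, and a valid coloring is given. Then one of the following holds:
\begin{itemize}
\item[$(i)$] $G$ contains a $TK_5$ with all branch vertices in $X$.
\item[$(ii)$] $G$, or $G/e$ for some edge $e$, is $4$-connected and nonplanar and has a patch $(X',K')$, where $X'\subseteq X$ contains no attachment of $(X,K)$ and no end of $e$.
\item[$(iii)$] Some hub of $X$ has a split that is not proper.
\item[$(iv)$] Every hub $x$ of $X$ has a split. Every split $(R,S)$ of $x$ is proper and has width at least $4$, and each vertex of $N_Y(R)$ lies on a face incident with $A(x)$.
\end{itemize}
\end{lem}

\pf Assume that $(i)$, $(ii)$ and $(iii)$ fail. By Lemma~\ref{inner},
\claim{1}{every nonempty subset of $V(Y)$ with no attachment has at least five neighbors.}

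Let $x$ be a hub and $A=A(x)$. By (1), deleting at most two vertices of $Y-C$ from $Y$ leaves a 2-connected graph. So the faces at $x$ form a wheel, whose rim is a cycle through the five neighbors of $x$ and the $|A|$ further vertices of $A$. Likewise, if $A\ne\emptyset$, the face of $Y-A$ containing $A$ is bounded by a cycle $C_A$, and $x\in V(C_A)\subseteq X$.

Consider the matroid of Lemma~\ref{fan} for $Y-A$, $x$ and $U=\emptyset$. Any two elements are independent, as $Y-A$ is 2-connected.

\claim{2}{No four alternating vertices are independent.}
Otherwise, take the four paths and shorten each so that it contains only one neighbor of $x$. Each now meets the rim once, and by planarity they meet the rim and $C$ in the same cyclic order. Together with the rim and the two paths given by validity, they form a $TK_5$ as in $(i)$.

\claim{3}{The set of attachments has rank at least 4.}
Suppose not. Then for some $Z$ with $|Z|\le3$, the component $S$ of $Y-(A\cup Z)$ containing $x$ has no attachment. By (1), $N(S)=A\cup Z$ and $A=\{s,s'\}$ has two vertices. Let $e=ss'$.

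If a 4-cut of $G$ contains $A$, then $C_A$ meets every component left by the cut, so the other two vertices of the cut lie on $C_A$. A component not containing $M$ then contradicts (1). So $G/e$ is 4-connected. In a plane drawing of $G/e$, the edges at the new vertex would occur in the order given by $C_A$, and we could restore $e$ without crossings. So $G/e$ is nonplanar.

Suppose $w\in S$ is adjacent to both $s$ and $s'$. By (1), the triangle $wss'$ bounds a face. So $C_A$ consists of two paths from $x$ to $w$, one containing $N(s)-s'$ and the other containing $N(s')-s$. One of them has at most one vertex in $Z$, and so lies in $S\cup Z$. Then $S+s$ or $S+s'$ contradicts (1). Hence the vertices of $S$ keep their degrees in $G/e$. Now Lemma~\ref{inner}, applied in $G/e$, gives $(ii)$. This proves (3).

\claim{4}{$x$ has a split.}
A colored vertex outside an alternating quadruple lies on $C$ between two consecutive members, and can replace the one that has its color. Choose alternating $t_1,t_2,t_3,t_4$ of maximum rank. By (2) and (3), some attachment $t$ is outside their span. By symmetry, assume $t$ is red and can replace $t_1$. Let $\Lambda=\{t_2,t_3,t_4\}$. By maximality, $\Lambda$ has rank 2 and $\Lambda+t_1$ has rank 3, so $\Lambda+t_1+t$ has rank 4.

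Suppose a blue vertex $t'$ is outside the span of $\Lambda$. Then some $t^*\in\{t_1,t\}$ is outside the span of $\Lambda+t'$. In the alternating quadruple $\Lambda+t^*$, replace $t_2$ or $t_4$ by $t'$. Since any two elements of $\Lambda$ span $\Lambda$, the result contradicts (2).

So some set $\{z,z'\}$ meets all paths in $Y-A$ from $x$ to $\Lambda$ or to a blue vertex, but not all paths from $x$ to $t_1$. The two subpaths of $C-t_3$ from $t_1$ to $t_2$ and to $t_4$ each contain one of $z,z'$. Taking for $R$ the component containing $t_3$ proves (4).

\medskip

Let $(R,S)$ be a split of $x$. It is proper, so $C_A$ meets $R$. Hence $z,z'\in V(C_A)$, and $C_A-\{z,z'\}$ consists of a path in $R$ and a path containing $x$. This gives the last assertion of $(iv)$.

It remains to bound the width. Suppose some hub $x$ has a split $(R,S)$ of width at most 3, and choose these with $|S|$ minimum. Let $X'$ be the component of $S-K$ containing $x$; it contains at least three neighbors of $x$. For each run in $S$, add a vertex in the outer face adjacent to the vertices of that run. Let $N$ consist of these new vertices, $S\cap K$ and $N_Y(R)$, and let $\Pi$ be the plane graph induced by $X'\cup N$.

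Since $R$ is connected and meets $C$, the set $N$ is on the outer face of $\Pi$. No vertex of $S$ has both colors, so the vertices of $X'$ have degree at least 5 in $\Pi$. A vertex of $A-N_Y(R)$ has a neighbor on the path of $C_A-\{z,z'\}$ containing $x$, and so is in $X'$. Thus the fifth face at $x$ is a face of $\Pi$. It has length $3+|A|$ and is incident with $N$, while $|N|\le 5+|A|$. By Lemma~\ref{hub}, $X'$ has a hub $x'$.

Let $(R',S')$ be a split of $x'$. Then $N_Y(R')\subseteq X'$. The connected set $R\cup N_Y(R)$ avoids $X'$ and contains both colors, so it lies in $R'$. Hence $S'$ is a proper subset of $S$, and $(R',S')$ has width at most 3. This contradicts the choice of $S$. \qed

\begin{lem}\label{patch}
If $(X,K)$ is a patch of a $4$-connected nonplanar graph $G$, then $G$ contains a $TK_5$ with all branch vertices in $X$.
\end{lem}

\pf Take a counterexample with $|X|$ minimum and then $|K|$ minimum. Note that $|X|\ge2$, and that every vertex of $K$ has a neighbor in $X$.

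\claim{1}{$X$ is connected, $|K|=3$, and every vertex of $K$ has at least two neighbors in $X$.}
By 4-connectivity, each component of $X$ contains an attachment, and so forms a patch with $K$. If $|K|<3$, we can move an attachment next to $K$ from $X$ to $K$. If $k\in K$ has only one neighbor $w$ in $X$, then $(X-w,K-k+w)$ is a patch, with $w$ drawn in the position of $k$. So (1) follows from minimality.

\claim{2}{$Y$ is 2-connected. If $Z$ is a 2-cut of $Y$, then $Y-Z$ has two components, one of which is a single vertex of $K$.}
Let $Z$ be a minimum cut of $Y$, and suppose $|Z|\le2$. Every component of $Y-Z$ contains an attachment. Let $S$ be a component with $|S\cap K|\le1$. If $|Z|=1$, slide the vertex of $Z$ along a path in $Y-S$ to the position of a vertex of $K-S$, chosen next to $S\cap K$ if that set is nonempty. If $|Z|=2$, then $Z$ lies on the outer cycle $C$, and there are just two components, one for each path of $C-Z$; a vertex of $S\cap K$ is then the first or last attachment on its path. In both cases, if $S\cap X\ne\emptyset$ then $(S\cap X,Z\cup(S\cap K))$ is a patch, and it is smaller by (1). So $S$ is a single vertex of $K$, and $|Z|=2$ by (1). This proves (2).

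\medskip

There are at least four attachments. Apply Lemma~\ref{cross} to them, in their order on $C$, in the graph obtained from $G$ by deleting $E(Y)$ and the other vertices of $Y$. As $G$ is nonplanar, we obtain two crossing paths. If both meet $M$, partition $M$ into two connected sets, a red one and a blue one, each containing the interior of one path. Give each attachment the colors of its neighbors in $M$. Otherwise, one path is an edge joining the first and last vertices of $K$. Then color all attachments red, and color the ends of this edge blue as well. In both cases the coloring is valid.

Apply Lemma~\ref{split}. By minimality, $(i)$ and $(ii)$ fail. If a split $(R,S)$ is not proper, then $R=\{k\}$ with $k\in K$ by (2). The two neighbors of $k$ are then attachments in $X$, which is impossible as $K$ is consecutive. So $(iv)$ holds. A split with $K\not\subseteq S$ has at most one run, and so has width at most 3. Hence
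\claim{3}{$K\subseteq S$ for every split $(R,S)$ of every hub of $X$.}

Let $X_0$ be a smallest set $R$ with $|R|\ge2$ that occurs in a split $(R,S)$; if there is none, let $X_0=X$. Let $N$ consist of $N_Y(X_0)$ and one new vertex adjacent to the attachments in $X_0$. Then $|N|\le5$, and $N$ is on the outer face of the graph induced by $X_0\cup N$. (When $X_0=R$, the fifth face of the hub becomes part of that outer face, because $S$ joins the hub to $C$.) Every hub $x$ has a proper split, so $A(x)\neq\emptyset$. By Lemma~\ref{hub}, $X_0$ has distinct hubs $x_1,x_2$. Let $(R_i,S_i)$ be a split of $x_i$.

\claim{4}{$|R_1|=|R_2|=1$.}
This is clear if $X_0=X$. If $X_0=R$, then $N_Y(R_i)\subseteq R$. The set $S\cup N_Y(R)$ is connected and contains $K$, so it lies in $S_i$. Hence $R_i$ is a proper subset of $R$, and (4) follows.

\medskip

Let $R_i=\{y_i\}$. By (3), $S_1$ and $S_2$ miss the same color, say blue. For each $i$, the blue vertices are the two neighbors of $y_i$ on $C$ and possibly $y_i$. Since $|V(C)|\ge6$, we have $y_1=y_2$. This vertex has degree at least 4 in $Y$. So it has two neighbors $s,s'$ off $C$, and $A(x_1)=A(x_2)=\{s,s'\}$. The triangle $y_1ss'$ bounds a face, as $G$ is 4-connected. Thus both $x_1$ and $x_2$ are the vertex opposite $ss'$ on the other face at $ss'$, a contradiction. \qed

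\section{Critical $K_5$ minors}

We first use Section 3 to treat a set with few neighbors that lies in a $K_5$-minor-free contraction.

\begin{lem}\label{small}
Let $G$ be a $4$-connected nonplanar graph. Let $D\subseteq O\subseteq V(G)$ be nonempty connected sets such that $G/O$ has no $K_5$ minor, and let $u\in O-D$. Let $X\subseteq V(G)-O$ be nonempty and $K=N(X)-O$. Suppose that
\begin{itemize}
\item[{\rm(a)}] each vertex of $X$ has degree at least $5$, at most one neighbor in $D$, and no neighbor in $O-(D+u)$,
\item[{\rm(b)}] $|K|\le2$, any two vertices of $K$ are joined by a path in $G-(O\cup X)$, and each vertex of $K$ has a neighbor outside $X\cup K\cup\{u\}$, and
\item[{\rm(c)}] if $K\ne\emptyset$ and some vertex of $X$ has two neighbors in $O$, then $G-(D\cup X)$ has a path from $K$ to $u$.
\end{itemize}
Then $G$ contains a $TK_5$ whose branch vertices lie in $X+u$, and in which $u$, if it is a branch vertex, has at least three neighbors in $X$.
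\end{lem}

\pf Suppose not. Call a vertex of $X$ {\it red} if it has a neighbor in $D$, {\it blue} if it is adjacent to $u$, and a {\it corner} if it is both. If $K=\emptyset$, move a red vertex, a corner if possible, from $X$ to $K$; this preserves (a)--(c). So assume $K\ne\emptyset$ and, subject to this, that $|X\cup K|$ is minimum. Let $J=G[X\cup K]$, with the edge $ab$ added if $K=\{a,b\}$. By 4-connectivity, $G-(X\cup K\cup\{u\})$ is connected, and hence so is $M:=G-(X\cup K)$.

\claim{1}{$J$ is 3-connected.}
Vertices of $X$ have degree at least 3 in $J$. Suppose $K'$ is a minimal cut of $J$ with $|K'|\le2$, and let $X'$ be a component of $J-K'$ disjoint from $K$. Then $N(X')-O=K'$. If $K'\ne\emptyset$, then $J-X'$ is connected and each vertex of $K'$ has a neighbor in $J-(X'\cup K')$. As $ab$ can be replaced by the path in (b), the set $X'$ satisfies (a)--(c). This contradicts minimality, after moving a vertex as above if $K'=\emptyset$.

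\medskip

Form $J^+$ from $J$ by adding a vertex $o$ adjacent to $K$ and to all colored vertices. By (1) and the connectivity of $G$, the graph $J^+$ is 4-connected.

\claim{2}{$J^+$ is planar.}
If $|K|=1$ or $ab\in E(G)$, then $J^+=G/M$ is a minor of $G/O$, and we apply Lemma~\ref{wagner}. Otherwise some component of $M-O$ is adjacent to both $a$ and $b$, and by 4-connectivity also to $O$. So $G/O$ has as a minor the graph $J'$ obtained from $J^+$ by replacing the edges of the triangle $abo$ with a new vertex $y$ adjacent to $a,b,o$. This graph is 3-connected and not cubic, and if it is planar then so is $J^+$.

By Lemma~\ref{wagner}, we may thus assume that a 3-cut of $J'$ leaves at least three components. The only 3-cut avoiding $y$ is $\{a,b,o\}$, which leaves two. So the cut is $\{y,p,q\}$ for some $p,q$. Since $J^+-\{p,q\}$ is 2-connected, the components are the single vertices $a,b,o$. Hence $X=\{p,q\}$ and $J^+\cong K_5$. But $G-X$ is 2-connected, so by (b) the vertices $a,b$ and the contracted vertex lie in one block of $(G-X)/O$. A rooted triangle on these three vertices gives a $K_5$ minor in $G/O$, a contradiction. This proves (2).

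\medskip

Draw $J^+$ with $o$ in the outer face of $J$, and let $C_0$ be the outer cycle of $J$. Then $C_0$ contains all neighbors of $o$, and contains the edge $ab$ if $|K|=2$. The graph $I:=J-V(C_0)$ is connected, and every vertex of $C_0$ has a neighbor in $I$. Moreover, $(X,K)$ is a part in which $K$ is consecutive and $Y$ is 2-connected. Let $c$ be the number of corners. Then $c\ge1$ by Lemma~\ref{patch}.

\claim{3}{$X$ has a hub.}
Let $q_1,\ldots,q_c$ be the corners, in order along the path $C_0-K$. Let $C_1$ be the cycle of $G$ obtained from $C_0$ by replacing $ab$, if present, with the path in (b). If $c\ge4$, take $C_1$, the edges $uq_1,\ldots,uq_4$, a path from $q_1$ to $q_3$ through $D$, and a path from $q_2$ to $q_4$ through $I$. They form a $TK_5$ of the required kind. So $c\le3$.

Suppose $c=3$ and all vertices of $C_0-K$ are colored. Some $x\in V(I)$ has three paths through $I$ to $q_1,q_2,q_3$ that meet only in $x$. By 4-connectivity and Lemma~\ref{fan} with $U=V(C_0)$, there are four such paths, ending at $q_1,q_2,q_3$ and some $y\in V(C_0)$. If $y\notin K$, join $y$ to the opposite corner through one of $D$ and $u$, and join the other two corners through the other. With $C_1$, this gives a $TK_5$ with branch vertices $x,y,q_1,q_2,q_3$. If $y\in K$, extend the fourth path to $u$ using (b) and (c). Add the edges $uq_1,uq_2,uq_3$, the subpath of $C_0-K$ from $q_1$ to $q_3$, and a path from $q_1$ to $q_3$ through $D$. This gives a $TK_5$ with branch vertices $x,u,q_1,q_2,q_3$. Both are of the required kind.

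So either $c\le2$, or $c=3$ and $J^+$ has a face $f$ at $o$ with $|f|\ge4$. As the outer face of $J^+$, choose a face containing $K+o$, different from $f$ in the second case. Then (3) follows from Lemma~\ref{hub} with $N=K+o$.

\medskip

Let $y_1,\ldots,y_n$ be the colored vertices, in order along $C_0-K$. We have $n\ge3$, since otherwise Lemmas~\ref{inner} and \ref{patch} apply to the component of $X-\{y_1,\ldots,y_n\}$ containing $I$.

\claim{4}{There are $1<j<k$ such that $y_1$ and $y_k$ have one color $\alpha$, and $y_j$ has the other color $\beta$.}
It suffices to find such a triple $y_i,y_j,y_k$ with $i<j<k$, for then $y_1,y_j,y_k$ or $y_1,y_i,y_j$ will do. Suppose there is none. Then, up to reversing the order, the colored vertices before $q_1$ are only red and those after $q_1$ are only blue. So $u$ can be drawn on the boundary next to $K$, and $(X,K+u)$ is a patch. This contradicts Lemma~\ref{patch}, and proves (4).

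\medskip

Partition $M$ into connected sets, a red one containing $D$ and a blue one containing $u$, so that some vertex of $K$ has a neighbor of color $\beta$. If $\beta$ is red, take $M-u$ and $\{u\}$; if $\beta$ is blue, use the path in (c). Give the vertices of $K$ the colors of their neighbors in $M$. By (4) the coloring is valid, and we apply Lemma~\ref{split}. Outcomes $(i)$ and $(ii)$ give the required $TK_5$, the latter by Lemma~\ref{patch}.

Suppose $(R,S)$ is a split that is not proper. By (1), $|K|=2$ and we may assume $a\in S$ and $b\in R$. Then $a$ is the first or last attachment in $S$, and $S$ has no corner. So $(S-a,N_Y(R)+a)$ is a patch, contrary to Lemma~\ref{patch}.

Hence $(iv)$ holds, and by (3) some split $(R,S)$ has width at least 4. The attachments in $S$ must then consist of a run, the two vertices of $K$, and another run. So $S$ contains $y_1$ and $K$, and therefore both colors. This is a contradiction. \qed

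\medskip

We can now describe the graphs in which our contraction process stops.

\begin{lem}\label{critical}
Let $G$ be a $4$-connected nonplanar graph, $D\subseteq V(G)$ a connected set, $L=G-D$, and $\emptyset\ne F\subseteq N(D)$. Suppose each vertex of $L-F$ has degree at least $5$ in $G$ and at most one neighbor in $D$. Suppose also that $G/D$ has a $K_5$ minor, but $G/(D+u)$ has none for any $u\in F$. Then one of the following holds:
\begin{itemize}
\item[$(i)$] $G$ contains a $TK_5$ with no branch vertex in $D$ and at most one in $F$, and a branch vertex in $F$ has at most one of its four neighbors in $D\cup F$.
\item[$(ii)$] $V(L)=N(D)$ and $|V(L)-F|\le1$.
\end{itemize}
\end{lem}

\pf Assume that $(i)$ fails and $V(L)\ne F$. Call a nonempty subset of $V(L)-F$ {\it free}. Then no free set satisfies the hypotheses of Lemma~\ref{small}. Unless stated otherwise, we use that lemma with $u\in F$ and $O=D+u$, so that (a) is automatic. The case $K=\emptyset$ shows that
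\claim{1}{for each $u\in F$, every component of $L-u$ meets $F$. In particular, $|F|\ge2$.}

Let $d$ be the contracted vertex of $G/D$, and fix a $K_5$ minor of $G/D$. If $Z$ is a cut of $L$ with $|Z|\le2$, the branch sets avoiding $Z+d$ lie in one component of $L-Z$. Call the other components {\it small}. A $K_5$ minor remains if we delete the small components and make $Z+d$ a clique.

\claim{2}{$L$ is 2-connected.}
Let $Z$ be a minimal cut with $|Z|\le1$, and let $B$ be a small component. If $B$ met $F$, then contracting $B$ into $d$ would preserve a $K_5$ minor. So $B$ is free. Take $u\in F-Z$. By (1), $Z$ consists of one vertex, and this vertex has a neighbor outside $B+u$. So Lemma~\ref{small} applies to $B$, a contradiction.

\claim{3}{There is no free set $X$ such that $N_L(X)=\{p,q\}$ and $L-X$ has a path from $p$ to $q$.}
Otherwise, take a shortest path $P$ in $L-X$ from $\{p,q\}$ to $F$, say from $p$. Let $u=p$ and $O=D\cup V(P)$. Then $G/O$ has no $K_5$ minor, and $K=\{q\}$. Since $L-p$ is connected and meets $F$, the vertex $q$ has a neighbor in $G$ outside $X+p$. So Lemma~\ref{small} applies to $X$, a contradiction.

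\claim{4}{If $\{a,b\}$ is a cut of $L$, then $ab\notin E(L)$ and $L-\{a,b\}$ has exactly two components, one of which is the interior of an induced path from $a$ to $b$.}
By (3), every small component meets $F$. Let $f\in F$ be in a small component, and let $P$ be a path from $a$ to $b$ whose internal vertices, if any, lie in a small component. Suppose $f\notin V(P)$. By (2) there are two paths from $f$ to $P$ that meet only in $f$. Contracting them, apart from their ends on $P$, into $d$ produces a rooted triangle on $a,b,d$. So $G/(D+f)$ has a $K_5$ minor, a contradiction.

Thus every such $P$ contains every such $f$. Hence $ab\notin E(L)$, and there is just one small component $B$. Each component of $B-F$ has as its neighbors in $L$ two vertices of $(F\cap B)\cup\{a,b\}$ that are consecutive along $P$. By (3) there is no such component, and (4) follows.

\medskip

Since $L$ has a $K_4$ minor, (2) and (4) show that $L$ is a subdivision of a 3-connected graph. Call the paths of $L$ corresponding to its edges {\it segments}. Note that all vertices of degree at most 3 in $L$ belong to $F$.

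\claim{5}{For $u\in F$ and $a,b\in V(L-u)$, at most two components of $L-\{a,b,u\}$ are adjacent to both $a$ and $b$.}
Suppose $B_1,B_2,B_3$ are such components. By (4), we may assume that $B_1$ and $B_2$ are adjacent to $u$, and that $B_3$ is adjacent to $u$ or is the interior of a segment. By Lemma~\ref{small}, each $B_i$ meets $F$. So $G/(D\cup B_3)$ has no $K_5$ minor, and its contracted vertex is adjacent to each of $a,b,u,B_1,B_2$.

Suppose a path $P$ in $L-(B_1\cup B_2\cup B_3)$ joins two of $a,b,u$ and avoids the third, say $z$. Split $P$ into two subpaths. With $B_1+z$, $B_2$ and $D\cup B_3$ they form a $K_5$ minor. So there is no such path. By (2), it follows that $\{a,b,u\}$ spans no edge and $L-\{a,b,u\}$ has no further component.

Similarly, a rooted triangle on $a,b,u$ in $L[B_1\cup\{a,b,u\}]$ would form a $K_5$ minor with $B_2$ and $D\cup B_3$. So some $w\in B_1$ separates $a,b,u$ from each other in this graph. By (4), the graph is a subdivided $K_{1,3}$ with center $w$. The same holds for $B_2$, and by symmetry for $B_3$ if $B_3$ is adjacent to $u$. Thus all vertices other than $u$ have degree at most 3 in $L$. So $V(L)=F$, a contradiction.

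\claim{6}{$L$ is planar, and every vertex of $F$ shares a face of $L$ with every vertex of $N(D)$.}
Let $u\in F$, and let $W$ consist of $u$ and the internal vertices of the segments containing $u$. Then $W\subseteq F$, and $L-W$ is 2-connected. Let $H=G/(D\cup W)$. Every cut of $H$ of size at most 3 contains the contracted vertex. So $H$ is 3-connected, and by (5) no 3-cut leaves three components. A vertex of $L-F$ has degree at least 4 in $H$. By Lemma~\ref{wagner}, $H$ is planar.

Each component of $W-u$ is a path with one neighbor in $L-W$, and can be reinserted beside the edge from that neighbor to the contracted vertex. So $G/(D+u)$ is planar. Deleting edges gives a drawing of $L$ in which $u$ shares a face with each vertex of $N(D)$. As the drawing of $L$ is unique, (6) follows.

\claim{7}{$F$ lies on one face of $L$.}
Let $X$ be a component of $L-F$; so $N_L(X)\subseteq F$. If $|N_L(X)|=2$, then $F=N_L(X)$ by (2) and (3), and (7) follows from (6). So assume $|N_L(X)|\ge3$. We claim that some face $\phi$ contains three vertices of $N_L(X)$.

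Suppose first that $|N_L(X)|=3$ and there is no such face. The three pairs in $N_L(X)$ lie on three distinct faces. This gives a simple closed curve meeting $L$ exactly in $N_L(X)$. On the side not containing $X$, the boundaries of these faces join each two vertices of $N_L(X)$ by a path avoiding the third. So Lemma~\ref{small} applies to $X$, with any $u\in N_L(X)$, a contradiction.

If $|N_L(X)|\ge4$, let $f_1,f_2,f_3,f_4\in N_L(X)$ occur in this cyclic order around a spanning tree of $X$. Let $\phi$ be a face containing $f_1$ and $f_3$. A closed curve through $f_1,X,f_3,\phi$ separates $f_2$ from $f_4$. Since these two vertices share a face, they lie on $\phi$. This proves the claim.

So let $f_1,f_2,f_3\in N_L(X)$ lie on $\phi$. Contract $X$, and join a point of $\phi$ to $f_1,f_2,f_3$. We obtain a plane $K_{2,3}$ that enters no face other than $\phi$. Any other $f\in F$ is separated from some $f_i$ by a cycle of this $K_{2,3}$. By (6), $f$ lies on $\phi$. This proves (7).

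\medskip

Let $\phi$ be a face containing $F$. Since $G/D$ is nonplanar, some $w\in N(D)$ is not on $\phi$. Using (6), join both $w$ and a point of $\phi$ to all vertices of $F$ by curves through faces, forming a plane $K_{2,|F|}$. Suppose $L-(F+w)$ has a component $X$. It lies in one region of this drawing, so $N_L(X)\subseteq\{w,f,f'\}$ for some $f,f'\in F$ consecutive on $\phi$. The boundary of $\phi$ has a path $P$ from $f$ to $f'$ that contains $F$ and avoids $X$.

If $L-X$ has a path from $w$ to $P$, take a shortest one, and let $u\in\{f,f'\}$ not be its end. Then Lemma~\ref{small} applies to $X$, a contradiction. Otherwise, the union of $X$ and the component of $L-X$ containing $w$ contradicts (3). Hence $V(L)=F+w$, and $(ii)$ holds. \qed

\section{Finding $TK_5$}

In outcome $(ii)$ of Lemma~\ref{critical}, we will take four branch vertices in $L$. The next lemma finds the fifth in $D$.

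\begin{lem}\label{spider}
Let $H$ be a graph whose vertices are linearly ordered, beginning with a clique $B$ of size $2$ or $3$ and ending with four pairwise nonadjacent vertices $c_1,c_2,c_3,c_4\notin B$. Suppose the last vertex $c_4$ has a neighbor, and every other vertex outside $B$ has at least two earlier neighbors. Then one of the following holds:
\begin{itemize}
\item[$(i)$] Some $z\notin B\cup\{c_1,\ldots,c_4\}$ has paths to $c_1,\ldots,c_4$ that pairwise meet only in $z$.
\item[$(ii)$] $H-B$ has four disjoint paths starting at $c_1,\ldots,c_4$ such that all four last vertices have a neighbor in $B$, and three of them have at least two.
\end{itemize}
\end{lem}

\pf We grow four disjoint paths from the trivial paths $c_1,\ldots,c_4$, and call their last vertices {\it tips}. If no tip has an earlier neighbor outside $B$, then $(ii)$ holds. Otherwise, let $h$ be the latest tip with such a neighbor $z$. If $z$ is not a tip, extend the path ending at $h$ to $z$, and repeat. Each choice of $h$ is earlier than the previous one, so all vertices of the paths that precede $h$ are tips. In particular, the paths stay disjoint.

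Suppose $z$ is a tip. Then $z\notin\{c_1,\ldots,c_4\}$, as these are last and nonadjacent. Let $p,q$ be the other two tips, and let $H'$ be induced by $p$, $q$ and the vertices preceding $h$. A tip later than $h$ has all its earlier neighbors in $B$. So $H'$ is built from $B$ by adding vertices with at least two neighbors each, except that $c_4$ may be a tip whose only neighbor is in $B$. Apart from such a pendant vertex, $H'$ is therefore 2-connected. So $H'$ has paths from $z$ to $p$ and to $q$ that meet only in $z$. With the edge $zh$ and our four paths, they give $(i)$. \qed

\medskip

Theorem~\ref{main} is the case $Q=\{v\}$ of the following result.

\begin{theo}\label{clique}
Let $G$ be a $4$-connected nonplanar graph, and let $Q$ be a clique with $1\le|Q|\le3$ such that all vertices outside $Q$ have degree at least $5$. Then $G$ contains a $TK_5$ that uses at most one edge of $G[Q]$, and that has no branch vertex in $Q$ if $|Q|=1$.
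\end{theo}

\pf First, observe that
\claim{1}{if $|Q|\ge2$, it suffices to find a $TK_5$ with at most one branch vertex in $Q$, that vertex being incident with at most one edge of $G[Q]$ in the $TK_5$.}
Such a $TK_5$ does not contain three edges of $G[Q]$. If it contains two, they meet at a vertex of degree 2, and can be replaced by the third.

\medskip

Call $D\subseteq V(G)$ {\it admissible} if it can be obtained from a set $D_0$ by repeatedly adding a vertex with at least two neighbors in the current set, where
\begin{itemize}
\item[(A)] $D_0=D\cap Q\ne\emptyset$, or
\item[(B)] $D_0=M+r$, where $M\supseteq Q$ is connected, $r\in N(M)$, and no vertex outside $M$ has two neighbors in $M$.
\end{itemize}
Admissible sets are connected. A single vertex of $Q$ is admissible, and $G$ has a $K_5$ minor by Lemma~\ref{wagner}. So we may choose a maximal admissible set $D$ such that $G/D$ has a $K_5$ minor.

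Let $F$ consist of $Q-D$ and all vertices outside $D$ with at least two neighbors in $D$. If this set is empty, let $F$ instead consist of one vertex of $N(D)$. Then $D+u$ is admissible for each $u\in F$; in the second case, take $M=D$ in (B). Hence Lemma~\ref{critical} applies. We have $Q\subseteq D\cup F$ and $Q\cap D\neq\emptyset$, so its outcome $(i)$ finishes the proof by (1).

Assume outcome $(ii)$. Since $G-D$ has a $K_4$ minor, it contains a $TK_4$, say $T$, with branch vertices $c_1,c_2,c_3\in F$ and $c_4\in N(D)$. As $|F|\ge3$, we have $|D_0|\ge2$, and every vertex of $F$ has at least two neighbors in $D$.

Let $H$ consist of $G[D]$, the vertices $c_1,\ldots,c_4$, and their edges to $D$. In case (A), let $B=D_0$. In case (B), contract $M$ to a vertex $m$ in $H$, and let $B=\{m,r\}$; no vertex outside $M$ loses a neighbor. Apply Lemma~\ref{spider}, ordering $D$ as it was built. We will obtain four paths from a vertex $z\ne m$ to $c_1,\ldots,c_4$ that meet only in $z$. At most one of them uses $m$, and it can be routed through $M$. With $T$ they form a $TK_5$.

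If $(i)$ of Lemma~\ref{spider} holds, this $TK_5$ has no branch vertex in $D\cap Q$. There is at most one vertex in $Q-D$, and the $TK_5$ uses at most one edge from it to $D$. So we are done by (1). Now assume $(ii)$ of Lemma~\ref{spider}, and consider the last vertices of its four paths.

In case (B), three of them are adjacent to $r$, and the fourth is adjacent to $r$ or $m$. Take $z=r$; then no branch vertex is in $Q$. In case (A) we have $|Q|\ge2$. If $|B|=2$, let $z\in B$ be adjacent to all four last vertices. The $TK_5$ then misses the other vertex of $B$, and so uses at most one edge of $G[Q]$. If $|B|=3$, the last vertices send at least seven edges to $B$, so some $z\in B$ is adjacent to three of them. The fourth reaches $z$ using at most one edge of $G[Q]$. \qed

\medskip

\noindent{\it Proof of Theorem~\ref{side}.} Consider the nonempty sets $X$ with $|N(X)|\le3$ such that either $|N(X)|\le1$ or some component $Z$ of $G-(X\cup N(X))$ is adjacent to all of $N(X)$. A component of $G$ is such a set. Choose one with $|X\cup N(X)|$ minimum, and let $G'$ be obtained from $G[X\cup N(X)]$ by making $N(X)$ a clique. Note that $|V(G')|\ge6$.

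We claim that $G'$ is 4-connected. Suppose $W$ is a minimal cut with $|W|\le3$. Let $X'$ be a component of $G'-W$ disjoint from $N(X)$, and let $X''$ be another component. Then $N_G(X')=W$. If $X''$ misses $N(X)$ or $|N(X)|\le1$, then $X''$ is connected in $G$ and adjacent to all of $W$. Otherwise, $X''\cup Z$ has these properties. So $X'$ contradicts the choice of $X$.

If $G'$ is nonplanar, apply Theorem~\ref{clique} with $Q=N(X)$, or with any single vertex if $N(X)=\emptyset$. The resulting $TK_5$ uses at most one edge not in $G$, and this edge can be replaced by a path through $Z$, a contradiction. So $G'$ is planar. As it is 4-connected, $X$ is connected and the clique $N(X)$ lies on a face, which we take as the outer face. Finally, Lemma~\ref{hub} with $N=N(X)$ gives a hub of $X$. Two consecutive triangles at this hub form a $K_4^-$ in $G$. \qed

\end{document}
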